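# Orderability and the contact Arnold conjecture for all non-primitive prequantization spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a prequantization circle bundle over an arbitrary closed symplectic manifold, with Euler class divisible by a prime $p$. We prove that $Y$ is orderable, and that every contactomorphism in the identity component has a translated point for every contact form. For the connection form, in the nondegenerate case, there are at least $\dim H_*(Y;\mathbb F_p)$ translated points. No monotonicity, semipositivity or exact fillability is assumed. All three results follow from an equivariant Poincaré–Birkhoff theorem, proved by computing the Fredholm index of a continuation map.

## 1. Introduction

Put $S^1=\mathbb R/\mathbb Z$. A *prequantization space* is a principal $S^1$-bundle $Y\to M$ over a closed connected symplectic manifold $(M,\omega)$, with a connection form $\alpha$ such that $d\alpha$ is the pullback of $\omega$. Equivalently, $Y$ is the circle bundle of a negative line bundle. The form $\alpha$ is contact, and its Reeb flow $R_s$ is the circle action.

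Albers and Kang [AK1] showed that the Rabinowitz Floer homology of $Y$ in the line bundle often vanishes. It then gives no answer to two basic rigidity questions.

The first is due to Eliashberg and Polterovich [EP]. Is $Y$ *orderable*? Equivalently, does $\mathrm{Cont}_0(Y)$ contain no contractible positive loop?

The second is Sandon's contact Arnold conjecture [Sa]. A point $y$ is a *translated point* of $\phi\in \mathrm{Cont}_0(Y)$ for a contact form $\alpha'$ if $\phi(y)$ lies on the Reeb orbit of $y$ and $(\phi^*\alpha')_y=\alpha'_y$. The conjecture predicts at least as many translated points as a function on $Y$ must have critical points.

Some hypothesis is needed. The standard spheres of dimension at least three are not orderable [EKP] and have contactomorphisms without translated points [Ca]. Further non-orderable prequantization spaces appear in [HS].

### Results

Let $SY=((0,\infty)\times Y,\ d(r\alpha))$, and let $\Phi$ be the lift of $\phi$ that preserves $r\alpha$. Translated points for $\alpha$ correspond to solutions $(y,s)\in Y\times S^1$ of
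$$R_s\Phi(1,y)=(1,y). \tag{1}$$
A solution is *nondegenerate* if (1) is cut out transversally there. When $\Phi$ is instead a compactly supported Hamiltonian diffeomorphism of $SY$, solutions of (1) are called *leafwise intersections*.

**Theorem A.** *Suppose the Euler class of $Y$ is divisible by a prime $p$ in $H^2(M;\mathbb Z)$. If all translated points of $\phi\in\mathrm{Cont}_0(Y)$ for $\alpha$ are nondegenerate, then their number is at least*
$$\dim H_*(Y;\mathbb F_p)=2\dim H_*(M;\mathbb F_p).$$
*The same bound holds for the leafwise intersections of any compactly supported Hamiltonian diffeomorphism of $SY$, provided they are nondegenerate.*

The displayed equality follows from the Gysin sequence. If $M$ has an $\mathbb F_p$-perfect Morse function, the bound equals the minimal number of critical points of a Morse function on $Y$.

**Theorem B.** *Suppose the Euler class of $Y$ becomes divisible by a prime on some finite cover of $M$. Then:*

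1. *$Y$ is orderable.*
2. *Every $\phi\in\mathrm{Cont}_0(Y)$ has a translated point for every contact form defining the contact structure.*

Theorem B applies to the quotient of *any* prequantization space by $\mathbb Z/k\subset S^1$, for any $k\ge2$. It applies when the Euler class is non-primitive modulo torsion, since torsion classes in $H^2$ vanish on a finite cover. Over a simply connected base, it shows that a non-orderable prequantization space must be simply connected.

### Previous results

For real projective spaces, orderability follows from Givental's nonlinear Maslov index [Gi, EP]. Generating functions also treat lens spaces [GKPS] and certain monotone toric bases [BZ]. Floer theory applies when there is a Liouville filling with nonzero Rabinowitz Floer homology [AM].

Prequantization spaces were studied through Gysin sequences by Albers, Shelukhin and Zapolsky (as credited in [BKK]), by Albers and Kang [AK2], and by Bae, Kang and Kim [BKK]. The most general result I know is in [BKK]. It gives both conclusions of Theorem B for non-primitive Euler classes, assuming that
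$$A\in\pi_2(M),\ \omega(A)>0\quad\Longrightarrow\quad c_1(A)\ge2\ \text{ or }\ c_1(A)\le 2-\tfrac12\dim M.$$
This assumption fails for $(S^2)^3$ with unequal areas, and for every blow-up along a submanifold of real codimension four. The recent equivariant theory of Cant, Kilgore and Zhang [CKZ] requires a symplectically aspherical filling. Theorem B has no condition on spheres in $M$.

The Betti number bound was known for projective and lens spaces [Sa, GKPS], where it even holds without nondegeneracy [Al], and in the hypertight case [AFM, MN]. For monotone toric bases, Tervil [Te] proved a lower bound by the minimal Chern number. Theorem A allows every base.

This paper does not settle the remaining primitive cases, or the sharp count of degenerate translated points.

### Method

We write $Y=P/(\mathbb Z/p)$ and close up a long piece of $SP$ to a sphere bundle, on which $\mathbb Z/p$ fixes two sections. In Borel equivariant Floer theory, each section contributes a semi-infinite tower of generators. Each free orbit of fixed points contributes one generator. Twisting one section relative to the other shifts the towers, and free orbits must replace the generators lost at the bottom. A Fredholm index makes this count precise without computing any contribution of holomorphic spheres.

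The use of a finite symmetry goes back to Givental, and Borel constructions in Floer theory appear in [SS, CKZ]. The perturbation near the sections and the filtration by projection to a base are modelled on [AK1].

The only non-classical input is Bai and Xu's ordinary Hamiltonian Floer theory over $\mathbb Z$ on closed symplectic manifolds, from the preprint [BX]. Section 4.2 lists what we use.

## 2. An equivariant Poincaré–Birkhoff theorem

Fix a prime $p$, let $G=\mathbb Z/p\subset S^1$, and let $(P,\alpha)\to M$ be any prequantization space. Let $T$ be either a point or the torus $(\mathbb R^2/\mathbb Z^2,\ d\theta\wedge d\sigma)$. Put
$$N=M\times T,\qquad b=\dim H_*(N;\mathbb F_p).$$
Our convention is $\Omega(X_H,\cdot)=-dH$, and $\varphi_H$ denotes the time-one map. The function $r$ generates the circle action $R_s$ on $SP\times T$.

A *twist map* is the time-one map $\Psi$ of a $G$-invariant, time-dependent Hamiltonian on $SP\times T$ that equals $\lambda_-r+c_-$ for small $r$ and $\lambda_+r+c_+$ for large $r$. Here $\lambda_\pm,c_\pm$ are constants with $\lambda_\pm\notin\mathbb Z$. The Hamiltonian is part of the data. The *twist* is
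$$\tau=\lfloor\lambda_+\rfloor-\lfloor\lambda_-\rfloor.$$
Let $\mathrm{Fix}_0(\Psi)$ be the set of fixed points whose trajectories project to contractible loops in $T$. The group $G$ acts freely on this set.

**Theorem C.** *If all points of $\mathrm{Fix}_0(\Psi)$ are nondegenerate, then*
$$\#\big(\mathrm{Fix}_0(\Psi)/G\big)\ \ge\ 2b\,|\tau|.$$

When $M$ and $T$ are points, this is the classical count for an annulus. We first deduce Theorems A and B.

## 3. Proofs of Theorems A and B

Contact isotopies and contractible positive loops lift to finite covers. Translated points of a lift project to translated points. So in both theorems we may assume that the Euler class is divisible by $p$.

Then $Y=P/G$ for a prequantization space $P$, whose connection form is $1/p$ times the pullback of that of $Y$. Hamiltonian isotopies of $SY$ lift to isotopies of $SP$ with $G$-invariant Hamiltonians.

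Since $G$ acts freely, the usual genericity argument applies in the quotient. Thus any twist map can be made nondegenerate by precomposing it with a $C^\infty$-small equivariant Hamiltonian diffeomorphism supported near its compact fixed point set.

For a compact interval $I\subset(0,\infty)$ and $n\in\mathbb N$, let $h_n(r)$ be a function whose derivative increases from $0$ to $n$ within the interior of $I$. Then $\varphi_{h_n}=R_{h_n'(r)}$ preserves $r$ and is the identity outside $r^{-1}(I)$.

If $\psi$ is a twist map of twist zero, then $\varphi_{h_n}\psi$ has twist $n$. Its fixed points outside $r^{-1}(I)$ are those of $\psi$, and the two maps agree near them.

### Proof of Theorem A

Cutting off the Hamiltonian of $\Phi$ outside a large compact set reduces the first assertion to the second. Take $T$ to be a point, lift $\Phi$ to $SP$, and let $n_0$ be the number of leafwise intersections in $Y$.

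Choose $\lambda\notin\mathbb Z$ so that $\psi=R_\lambda\Phi$ has no fixed point on $\{r=1\}$. It is a twist map of twist zero. The equations
$$R_s\psi(z)=z,\qquad r(z)=\rho \tag{2}$$
have exactly $pn_0$ solutions for $\rho=1$, all transverse. These properties survive a small perturbation, so we may assume that $\psi$ is nondegenerate.

By compactness and the implicit function theorem, there is an interval $I$ around $1$ over which the solutions of (2) form $pn_0$ smooth curves $(z_i(\rho),s_i(\rho))$. We may assume $s_i(\rho)\in[\varepsilon,1-\varepsilon]$ for some $\varepsilon>0$. Choose $h_n$ so that
$$h_n''>\max_{i,\rho}|s_i'(\rho)|\qquad\text{wherever } h_n'\in[\varepsilon,n-\varepsilon].$$

The fixed points of $\varphi_{h_n}\psi$ in $r^{-1}(I)$ are the points $z_i(\rho)$ with $h_n'(\rho)-s_i(\rho)\in\mathbb Z$. The function $h_n'-s_i$ starts in $(-1,0)$, ends in $(n-1,n)$, and has positive derivative whenever its value is an integer. So each curve carries exactly $n$ fixed points.

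These fixed points are nondegenerate. Indeed, the equation $R_s\psi(z)=z$ cuts out the curves transversally, and the remaining equation $s=h_n'(r(\psi z))$ is transverse along them.

Theorem C now gives
$$n\,n_0+\#(\mathrm{Fix}(\psi)/G)\ \ge\ 2bn$$
for every $n$. Hence $n_0\ge2b$. ∎

### Proof of Theorem B(1)

Take $T$ to be the torus. For a Hamiltonian isotopy ending at $\Psi$, let $\Delta_\Psi(w)\in\mathbb R$ be the total change of $\sigma$ along the trajectory of $w$. This quantity is additive under composition and vanishes on $\mathrm{Fix}_0(\Psi)$. A Hamiltonian $K$ independent of $\sigma$ has $\dot\theta=0$ and $\dot\sigma=\partial_\theta K$.

We use a suspension, as in [EP]. Suppose $\phi_\theta$ is a contractible positive loop. Choose a smooth family $\phi_{\theta,t}$ with $\phi_{\theta,0}=\mathrm{id}$ and $\phi_{\theta,1}=\phi_\theta$. Its lift $\Phi_{\theta,t}$ to $SP$ is generated, in $t$, by a $G$-invariant Hamiltonian $K(t,z,\theta)$ that is homogeneous of degree one in $r$.

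For $u(\theta,t)=\Phi_{\theta,t}(z)$ we have $(r\alpha)(\partial_tu)=K$. Hamilton's equation then gives
$$\partial_t\big[(r\alpha)(\partial_\theta u)\big]=(\partial_\theta K)(t,u,\theta).$$
Viewing $K$ as a Hamiltonian on $SP\times T$, we obtain
$$\Delta_{\varphi_K}(z,\theta,\sigma)=(r\alpha)\big(\partial_\theta\Phi_{\theta,1}(z)\big)>0.$$

Let $I=[1,2]$. Change $K$ to $r/2$ at both ends, leaving it unchanged near all trajectories that start in $r^{-1}(I)$. After a small perturbation we get a nondegenerate twist map $\psi$ of twist zero, with $\Delta_\psi>0$ on $r^{-1}(I)$.

The flow of $h_n$ preserves $\sigma$, so $\mathrm{Fix}_0(\varphi_{h_n}\psi)$ misses $r^{-1}(I)$. It therefore consists of at most $\#\mathrm{Fix}(\psi)$ nondegenerate points. For large $n$ this contradicts Theorem C. ∎

### Proof of Theorem B(2)

Again let $T$ be the torus. Let $\alpha'$ be the lift to $P$ of the given contact form, with sign chosen so that $r'\alpha'=r\alpha$ defines a positive function $r'$. Then $r'$ is $G$-invariant, and its flow $R'_s$ lifts the Reeb flow of $\alpha'$. Choose $C\ge1$ with $r/C\le r'\le Cr$.

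Suppose $\phi$ has no translated point. Then its lift $\Phi$ satisfies
$$\mathrm{Fix}(R'_s\Phi)=\emptyset\qquad\text{for all }s\in\mathbb R. \tag{3}$$

Choose a smooth function $\beta$ with $\beta(x)=0$ for $x\le-1$ and $\beta(x)=x$ for $x\ge1$. For a large integer $\ell$, put
$$\rho_1=2+4C^2(1+\cos2\pi\theta),\qquad \rho_2=\ell\big(2+4C^2(1-\cos2\pi\theta)\big),$$
$$a(r,\theta)=\ell\,\beta(r-\rho_1(\theta))+\beta(r-\rho_2(\theta)).$$
Then $a=0$ for small $r$, and $a=(\ell+1)r+\text{const}$ for large $r$. Also, $\partial_ra$ is an integer outside
$$\Gamma=\textstyle\bigcup_i\{(r,\theta):|r-\rho_i(\theta)|\le1\}.$$
If a point has $(r,\theta)\in\Gamma$, then its coordinates $(r',\theta)$ lie in
$$\Gamma'=\textstyle\bigcup_i\{(r',\theta):\rho_i(\theta)/(2C)\le r'\le2C\rho_i(\theta)\}.$$

Since $\max\rho_i/\min\rho_i>4C^2$, neither piece of $\Gamma'$ contains a whole circle $\{r'\}\times S^1$. For large $\ell$ the two pieces occupy disjoint ranges of $r'$. So each slice of $\Gamma'$ is a proper closed subset of $S^1$, and some function on $S^1$ has derivative greater than $1$ near it. A partition of unity in $r'$ gives a compactly supported function $c(r',\theta)$ with $\partial_\theta c\ge1$ on $\Gamma'$.

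Choose a compact interval $I$ whose interior contains the $r$-range of $\Gamma$, and all numbers within a factor $C$ of the $r'$-range of $\operatorname{supp}c$. Cut off $\Phi\times\mathrm{id}_T$ to a twist map $\psi$ of twist zero, without changing the trajectories that start in $r^{-1}(I)$. By (3), $\psi$ has no fixed point in $r^{-1}(I)$. We can therefore make it nondegenerate while keeping $\psi=\Phi\times\mathrm{id}$ and $\Delta_\psi=0$ there.

Put
$$\Psi_n=\varphi_{na}\,\varphi_{Lc}\,\psi,\qquad L=1+n\max|\partial_\theta a|.$$
This is a twist map of twist $n(\ell+1)$. Let $w\in\mathrm{Fix}_0(\Psi_n)$ and $w'=\varphi_{Lc}\psi(w)$. The flow of $a$ preserves $(r,\theta)$, so $w$ and $w'$ have the same $(r,\theta)$. The flow of $c$ preserves $(r',\theta)$. There are three cases.

* If $(r,\theta)(w)\in\Gamma$, then $\Delta_{\Psi_n}(w)=n\,\partial_\theta a+L\,\partial_\theta c>0$. This is impossible.
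* If $r(w)\in I$ and $(r,\theta)(w)\notin\Gamma$, then $\varphi_{na}$ fixes the $SP$-component of $w'$. So the $SP$-component of $w$ is fixed by some $R'_s\Phi$, contradicting (3).
* If $r(w)\notin I$, then $\Psi_n=\psi$ near $w$.

Thus $\mathrm{Fix}_0(\Psi_n)$ consists of at most $\#\mathrm{Fix}(\psi)$ nondegenerate points. For large $n$ this contradicts Theorem C. ∎

## 4. Preliminaries for Theorem C

### 4.1. Passing to a closed manifold

Choose rational numbers $r_-<r_+$ inside the two linear ends of the Hamiltonian. Collapse the circle orbits on the boundary of $[r_-,r_+]\times P\times T$. This symplectic cut $(W,\Omega)$ is the projectivization of a rank two complex vector bundle over $N$.

The group $G$ fixes the two sections $F_\pm=\{r=r_\pm\}\cong N$ and acts freely outside $F=F_-\cup F_+$. Since $r_\pm$ are rational, $\Omega(\pi_2W)=\gamma\mathbb Z$ for some $\gamma>0$.

Consider $G$-invariant, $1$-periodic Hamiltonians $H$ on $W$ that equal a time-independent function $h(r)$ near $F$. We call $H$

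* *admissible* if $h'\notin\mathbb Z$ on punctured neighbourhoods of $r_\pm$;
* *regular* if $\lambda_\pm:=h'(r_\pm)\notin\mathbb Z$ and all $1$-periodic orbits outside $F$ are nondegenerate.

Orbits outside $F$ will be called *free*. For regular $H$, let $v(H)$ be the number of contractible free orbits modulo $G$, and put $\tau(H)=\lfloor\lambda_+\rfloor-\lfloor\lambda_-\rfloor$.

It suffices to prove
$$v(H)\ge 2b\,\tau(H) \tag{4}$$
for regular $H$ that are linear in $r$ near $F$. To see this, write the isotopy in Theorem C as $\varphi_h^t\psi_t$, with $h=h(r)$ and $\psi_t$ supported away from $F$. Reparametrizing $\psi_t$ makes the Hamiltonian periodic. A small perturbation makes it regular without changing $\#\mathrm{Fix}_0$. Orbits contractible in $W$ give points of $\mathrm{Fix}_0$. Finally, replacing $H$ by $-H(-t,\cdot)$ preserves $v$ and reverses the sign of $\tau$.

### 4.2. Floer theory over $\mathbb F_p$

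Let $(X,\Omega)$ be closed with $\Omega(\pi_2X)=\gamma\mathbb Z$, and let $J$ be any compatible almost complex structure. Put $\mathbb K=\mathbb F_p((q))$. We use the action
$$\mathcal A_K(x,\bar x)=\int K(t,x(t))\,dt-\int\bar x^*\Omega$$
and the equation $\partial_su+J(\partial_tu-X_K)=0$. The variable $q$ acts by recapping and lowers action by $\gamma$. We normalize the Conley–Zehnder degree to be the Morse index for small Morse functions.

We use the following properties of the theory in [BX], after changing coefficients to $\mathbb K$.

**(F1)** A nondegenerate Hamiltonian $K$ has a Floer complex $(CF(K),d)$ generated by its contractible orbits. Its homology has dimension $\dim H_*(X;\mathbb F_p)$ over $\mathbb K$.

**(F2)** The linear interpolations from $K$ to $K'$ and back give chain maps $\kappa$ and $\kappa'$. The constant homotopy at $K$ gives a chain map $\iota$. They satisfy $\kappa'\kappa-\iota=d\Theta+\Theta d$, where $\Theta$ is defined by the usual family of homotopies that move linearly from $K$ towards $K'$ and back.

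**(F3)** If a coefficient of one of these maps is nonzero, then the corresponding moduli space of broken solutions, with sphere bubbles allowed, is nonempty. For the cappings related by these solutions, $d$ has degree $-1$ and continuation maps have degree $0$.

**(F4)** If that compactified moduli space is a finite set of regular, unbroken cylinders without bubbles, then the coefficient is their usual signed count.

Properties (F1) and (F2) come from the Floer complex, continuation and PSS theorems in the introduction of [BX], together with the constructions proving them. Properties (F3) and (F4) follow from the definition of the coefficients there. Each coefficient counts the isotropy-free zeros of a small perturbation of a Kuranishi section for the relevant moduli space.

By (F3) and (F4), $\iota$ is triangular for the action filtration with diagonal entries $\pm1$. It is therefore inverted by a geometric series. Replacing $\kappa'$ and $\Theta$ by $\iota^{-1}\kappa'$ and $\iota^{-1}\Theta$, we have
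$$\kappa'\kappa=1+d\Theta+\Theta d. \tag{5}$$
Nonzero coefficients of these maps still give chains of solutions. By the energy identity, $\kappa$ and $\kappa'$ raise action by at most $\max|K-K'|$, and $\Theta$ by at most twice this.

### 4.3. Trajectories of small energy

Choose Morse functions $g_M$ and $g_T$, with compatible almost complex structures on $M$ and $T$ for which they are Morse–Smale. Put $g=g_M+g_T$. On $W$, let $J$ be standard on the $\mathbb{CP}^1$-fibres and lifted from $N$ on the horizontal spaces. It is compatible with $\Omega$ and circle invariant.

**Lemma 1.** *Let $H_*$ be admissible and $\zeta>0$. There are $\delta\in(0,\gamma)$ and an open $C^\infty$-neighbourhood $\mathcal U$ of $H_*$ with the following property. If $u$ is a Floer or continuation cylinder for Hamiltonians in $\mathcal U$ and has energy less than $\delta$, then every loop $u(s,\cdot)$ is $\zeta$-close in $C^0$ to a $1$-periodic orbit of $H_*$.*

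*Proof.* Otherwise there are Hamiltonians converging to $H_*$, solutions $u_j$ with energy tending to zero, and loops $u_j(s_j,\cdot)$ violating the conclusion. Small energy excludes bubbling. So a subsequence of $u_j(s_j+\cdot,\cdot)$ converges in $C^\infty_{\rm loc}$ to a zero-energy solution for $H_*$. Such a solution is a periodic orbit, which is a contradiction. ∎

The free orbits of an admissible $H_*$ stay a positive distance from $F$. Take $\zeta$ much smaller than this distance and than the injectivity radius. Call a capped loop *small near $F_\pm$* if it is $\zeta$-close to a constant loop in $F_\pm$ and is capped inside a small ball. Lemma 1 and continuity in $s$ give:

> **Locality.** A broken solution of total energy less than $\delta$, for Hamiltonians in $\mathcal U$, has no bubbles. If it starts at a capped orbit that is small near $F_\pm$, it ends at one that is small near the same section.

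Now let $H$ be regular. Put
$$\hat g=\chi(r)\,(r g_M+g_T),$$
where $\chi=1$ near $r_\pm$, and $\chi$ is supported in collars on which $H=h(r)$ and $h'\notin\mathbb Z$. Where $\chi=1$, the Hamiltonian vector field of $H+\varepsilon\hat g$ is
$$(h'(r)+\varepsilon g_M)\,X_r+\varepsilon X_g^{\rm hor}, \tag{6}$$
with $X_g^{\rm hor}$ the horizontal lift of $X_g$.

For small $\varepsilon>0$, the orbits of $H+\varepsilon\hat g$ are therefore the free orbits of $H$ and the critical points of $g$ on $F_\pm$. All are nondegenerate. The circle acts on the normal bundles of $F_-$ and $F_+$ with weights $1$ and $-1$. So a critical point $x\in F_\pm$ with its constant capping has degree $\mathrm{ind}_g(x)+\nu_\pm(H)$, where
$$\nu_-=-2\lfloor\lambda_-\rfloor,\qquad \nu_+=2\lfloor\lambda_+\rfloor+2,\qquad \nu_-+\nu_+=2\tau+2. \tag{7}$$

**Lemma 2.** *There is $\delta_H>0$ such that, for all small $\varepsilon$, every Floer cylinder of $H+\varepsilon\hat g$ with energy less than $\delta_H$ is either a trivial cylinder or a negative gradient line of $\varepsilon g$ in $F_\pm$. These cylinders are regular and carry the signs of Morse theory.*

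*Proof.* Apply Lemma 1 with $H_*=H$. A cylinder that stays near one free orbit has zero energy and is trivial. Any other cylinder stays near $F_-$ or $F_+$.

By (6), its projection $\bar u$ to $N$ is a Floer cylinder for $\varepsilon g$ of small energy. We recall why it is independent of $t$ (compare [SZ, Theorem 7.3]). Since bubbling is excluded, $|d\bar u|$ is uniformly small. The linearized equation for $\xi=\partial_t\bar u$ and integration by parts give $\|\nabla\xi\|_{L^2}\le o(1)\|\xi\|_{L^2}$ as $\varepsilon,\delta_H\to0$. The Poincaré inequality for short loops gives $\|\xi\|_{L^2}\le \text{const}\cdot\|\nabla_t\xi\|_{L^2}$. Hence $\xi=0$. Regularity in $N$ follows from the Morse–Smale condition and Fourier expansion in $t$.

In a parallel frame along $\bar u$, the fibre coordinate $w$ satisfies
$$\partial_sw+i\partial_tw+2\pi\mu(s,t)\,w=0,$$
where $\mu$ is uniformly close to $\lambda_-$ or to $-\lambda_+$. For constant $\mu\notin\mathbb Z$ this operator is invertible from $W^{1,2}$ to $L^2$, and invertibility survives small perturbations. Thus $w=0$. The normal linearization has the same form. It is invertible and complex linear, so it affects neither regularity nor signs. ∎

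### 4.4. Closed manifolds for the Borel construction

The next lemma is a variant of the Godeaux–Serre construction.

**Lemma 3.** *For each odd $m\ge3$ there are a closed symplectic manifold $B$ with $\pi_2(B)=0$, a $G$-cover $Z\to B$, and a Morse function $f:B\to[0,1]$ with a sublevel set $B'$, such that:*

1. *The critical points in $B'$ are $e_0,\dots,e_m$, with $\mathrm{ind}(e_k)=k$ and $f(e_0)<\dots<f(e_m)$.*
2. *The cover over $B'$ is homotopy equivalent to $S^m\to S^m/G$.*
3. *The map $H_*(B';\mathbb F_p)\to H_*(B;\mathbb F_p)$ is injective.*

*Proof.* For an elliptic curve $\mathcal E$, cyclic permutation acts on the abelian variety $\{z\in \mathcal E^p:\sum z_i=0\}$ with finitely many fixed points. Let $\mathbb A$ be a power of this variety with complex dimension at least $m+3$.

Let $B$ be a generic hyperplane section of the projective variety $\mathbb A/G$. It is smooth and misses the images of the fixed points. Its preimage $Z$ is a smooth ample divisor on which $G$ acts freely. By the Lefschetz theorem, $(\mathbb A,Z)$ is $(m+2)$-connected. In particular $\pi_2(B)=\pi_2(Z)=0$.

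Since $S^m$ is a free $G$-complex, the constant equivariant map $S^m\to\{0\}\subset\mathbb A$ can be deformed equivariantly into $Z$, cell by cell. Perturb the induced map $S^m/G\to B$ to an embedding. Its composition with the classifying map $B\to BG$ is the standard map, which is injective on mod $p$ homology.

The lens space $S^m/G$ has a Morse function with one critical point of each index, in increasing order. Add the squared normal distance on a tubular neighbourhood. After scaling the first function, a sublevel set $B'$ of the sum is a disc bundle over the lens space. Extend to a Morse function with larger values outside $B'$, and rescale. ∎

The mod $p$ Morse differential on $B'$ vanishes, since $\dim H_*(S^m/G;\mathbb F_p)=m+1$.

## 5. Proof of Theorem C

### 5.1. A chain of small steps

Let $H$ be as in (4), and put $H_0=r/2$. Then $v(H_0)=\tau(H_0)=0$. Every member of the path
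$$(1-s)H_0+sH+s(1-s)r^2,\qquad s\in[0,1],$$
is admissible, because for $0<s<1$ it is strictly convex in $r$ near $F$.

For each member, choose $\delta$ and $\mathcal U$ as in the locality statement. Shrink $\mathcal U$ so that any two of its elements differ by less than $\delta/4$ in $C^0$.

Every member can be approximated by regular Hamiltonians: add a small multiple of $r$, then perturb equivariantly away from $F$. By compactness there are regular Hamiltonians
$$H_0,H_1,\dots,H_l=H$$
such that each consecutive pair lies in one of the sets $\mathcal U$. Write $\delta_i$ for the constant belonging to the pair $H_i,H_{i+1}$, and put
$$\eta_i=\max|H_i-H_{i+1}|<\delta_i/4.$$
Fix one function $\hat g$ that works for all the $H_i$.

### 5.2. The Borel complexes

For each odd $m\ge3$, take $B,Z,f$ from Lemma 3, with a compatible almost complex structure on $B$ for which $f$ is Morse–Smale. Consider the closed symplectic manifold
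$$X_m=(W\times Z)/G$$
with the product almost complex structure. Apply §4.2 to the nondegenerate Hamiltonians
$$H_i+\varepsilon_m(\hat g+f),$$
where the numbers $\varepsilon_m>0$ are sufficiently small and tend to zero.

Every Floer or continuation cylinder projects to a Floer cylinder of $\varepsilon_mf$ in $B$. Since $\pi_2(B)=0$, bubbles project to points, and the value of $f$ cannot increase from input to output. By (F3), all the maps in (5) preserve the subcomplexes generated by orbits over $B'$.

Choose a lift of each $e_k$ to $Z$. The generators of these subcomplexes become pairs $(x,k)$, where $0\le k\le m$ and $x$ is a capped orbit of $H_i+\varepsilon_m\hat g$. The set of possible $x$ is independent of $m$, and none of our maps increases $k$.

Each $x$ is also an orbit of $H_i$. From now on, the *action* of $(x,k)$ means $\mathcal A_{H_i}(x)$. A *term* of a map is a nonzero matrix entry between capped generators. Its *drop* is the action of its input minus the action of its output.

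The possible drops lie in a fixed finite union of cosets of $\gamma\mathbb Z$. They differ from the true action differences in $X_m$ by $O(\varepsilon_m)$. So for small $\varepsilon_m$:

* the drops of $d$ are nonnegative;
* the drops of $\kappa$ and $\kappa'$ between $H_i$ and $H_{i+1}$ are at least $-\eta_i$;
* the drops of $\Theta$ are at least $-2\eta_i$.

**Passing to the limit.** There are countably many matrix entries, each in the finite field $\mathbb F_p$. Pass to a subsequence of $m$ along which every entry is eventually constant.

Let $C_i$ be the space of formal $\mathbb F_p$-sums of generators $(x,k)$, now with any $k\ge0$, that have finitely many terms above each action level. The limiting entries define $\mathbb K$-linear maps $d,\kappa,\kappa',\Theta$ on these spaces.

Each entry of a composite of two such maps is a sum over a finite set independent of $m$. This is because $k$ never increases and drops are bounded below. Hence $d^2=0$, the chain map identities, and (5) all hold in the limit. No compatibility between the perturbations for different $m$ is needed.

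Call $(x,k)$ small near $F_\pm$ if $x$ is, and give it degree $\deg x+k$. The limiting maps have the following property.

**(L)** Consider a term of $d$ on $C_i$ or $C_{i+1}$, or of $\kappa:C_i\to C_{i+1}$, with drop less than $\delta_i-\eta_i$. If its input is small near $F_\pm$, then its output is small near the same section. The degree changes by $-1$ for $d$ and by $0$ for $\kappa$.

Indeed, for large $m$, (F3) gives a broken solution of energy less than $\delta_i$. It lifts to $W\times Z$, and locality applies to its $W$-component.

### 5.3. Minimal models

Write $d=d^0+d^+$, where $d^0$ consists of the terms of drop zero. The drops of $d^+$ are bounded below by a positive constant.

For finite $m$, trajectories contributing to $d^0$ have energy $O(\varepsilon_m)$. Lemma 2 describes their $W$-components. The same argument shows that their $Z$-components are regular gradient lines. By (F4), with suitable signs for the generators, the $d^0$-complex is the $\mathbb K$-linear extension of a direct sum of the following complexes:

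* for each of $F_\pm$, the complex $CM_*(g)\otimes\langle e_0,\dots,e_m\rangle$, with the Morse differential on the first factor;
* for each $G$-orbit of contractible free orbits, the Morse complex of the preimage of $B'$ in $Z$.

A summand of the second kind has the homology of $S^m$. In the limit, its homology is one-dimensional. Thus
$$D_i:=H(C_i,d^0)=\widehat E_i\oplus V_i,\qquad \dim_{\mathbb K}V_i=v(H_i). \tag{8}$$
Here $\widehat E_i$ is the completed $\mathbb K$-linear extension of $E_i^-\oplus E_i^+$, where
$$E_i^\pm=H_*(N;\mathbb F_p)\otimes\langle e_0,e_1,\dots\rangle$$
with degrees raised by $\nu_\pm(H_i)$. The space $E_i^\pm$ has dimension $b$ in every sufficiently large degree.

On each summand choose a graded contraction onto its homology, defined over $\mathbb F_p$. On the summands for $F_\pm$, use a contraction of $CM_*(g)$ tensored with the identity. This gives an inclusion $\mathsf i$, a projection $\mathsf p$ and a homotopy $\mathsf h$, all of drop zero, with
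$$1-\mathsf{ip}=d^0\mathsf h+\mathsf hd^0.$$
The homological perturbation lemma [Cr] gives a differential on $D_i$,
$$\partial=\mathsf p\,d^+(1+\mathsf hd^+)^{-1}\mathsf i, \tag{9}$$
and mutually inverse homotopy equivalences $(1+\mathsf hd^+)^{-1}\mathsf i$ and $\mathsf p(1+d^+\mathsf h)^{-1}$ between $(D_i,\partial)$ and $(C_i,d)$. The geometric series converge because the drops of $d^+$ are uniformly positive.

The continuation maps become chain maps
$$\bar\kappa_i=\mathsf p(1+d^+\mathsf h)^{-1}\,\kappa\,(1+\mathsf hd^+)^{-1}\mathsf i:\ D_i\to D_{i+1}, \tag{10}$$
and likewise $\bar\kappa_i':D_{i+1}\to D_i$. Their drops are at least $-\eta_i$, and $\bar\kappa'_i\bar\kappa_i$ is chain homotopic to the identity.

**Lemma 4.** *The differential $\partial$ on $D_0$ vanishes.*

*Proof.* Fix $m$ and consider the whole Floer complex of $H_0+\varepsilon_m(\hat g+f)$ on $X_m$. There are no free orbits, so its $d^0$-complex is the Morse complex of $F\times B$. The homology of that complex has dimension $2b\dim H_*(B;\mathbb F_p)$.

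The manifold $X_m$ is the projectivization of a rank two complex bundle over $N\times B$. By Leray–Hirsch and (F1), the Floer homology has the same dimension. So the transferred differential on this finite-dimensional model vanishes, for any choice of contraction.

By Lemma 3(3), $\langle e_0,\dots,e_m\rangle$ is a direct summand of the Morse complex of $f$. We may therefore choose the contraction to extend the one fixed above. It follows that (9) vanishes on the generators over $B'$.

Each entry of (9) depends on finitely many entries of $d$, because $k$ does not increase and the drops of $d^+$ are uniformly positive. So it also vanishes in the limit. ∎

### 5.4. The index

Call a $\mathbb K$-linear map *Fredholm* if its kernel and cokernel are finite-dimensional, and put $\operatorname{ind}=\dim\ker-\dim\operatorname{coker}$. The index is additive under composition and unchanged by adding a map of finite rank. If $Q$ and $QA$ are Fredholm, so is $A$. If the drops of $S$ are bounded below by a positive constant, then $1+S$ is invertible.

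We write $\equiv$ for equality modulo maps of finite rank.

**Lemma 5.** *Suppose $\partial$ has finite rank on $D_i$. Then $\bar\kappa_i$ is Fredholm, with*
$$\operatorname{ind}\bar\kappa_i=2b\big(\tau(H_{i+1})-\tau(H_i)\big)+v(H_i)-v(H_{i+1}),$$
*and $\partial$ has finite rank on $D_{i+1}$.*

*Proof.* Write $\delta=\delta_i$ and $\eta=\eta_i$. Let $A:\widehat E_i\to\widehat E_{i+1}$ and $A':\widehat E_{i+1}\to\widehat E_i$ be the blocks of $\bar\kappa_i$ and $\bar\kappa_i'$ in the splitting (8).

Since $\bar\kappa_i'\bar\kappa_i$ is homotopic to the identity and $\partial$ has finite rank, $\bar\kappa_i'\bar\kappa_i\equiv1$. Since $V_{i+1}$ is finite-dimensional, $A'A\equiv1$.

Split $A=A_0+A_1$, where $A_0$ consists of the terms of drop less than $\delta/2$.

*Step 1: $A_0$ is graded.* Expand (10). Each product contributing to $A_0$ contains one term of $\kappa$, and equally many terms of $d^+$ and of $\mathsf h$. The term of $\kappa$ has drop at least $-\eta$, and all other factors have nonnegative drop. So every factor has drop less than $\delta/2+\eta<\delta-\eta$, and (L) applies to each factor $d^+$ or $\kappa$.

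The maps $\mathsf i,\mathsf p,\mathsf h$ also preserve smallness near each section, and have degrees $0,0,1$. Hence $A_0$ is the extension of two degree-preserving $\mathbb F_p$-linear maps
$$E_i^-\to E_{i+1}^-,\qquad E_i^+\to E_{i+1}^+.$$
Their drops are the constants $(H_i-H_{i+1})|_{F_\pm}$, which lie in $[-\eta,\eta]$.

*Step 2: $A_0$ is Fredholm.* The drops of $A'A_1$ are at least $\delta/2-\eta>0$. So
$$A'A_0\equiv1-A'A_1$$
is an invertible map plus a map of finite rank. Therefore $\ker A_0$ is finite-dimensional, and the two graded maps are injective in all large degrees.

In those degrees the source and target both have dimension $b$, so the maps are bijective. Let $Q$ be their inverse in large degrees and zero in the remaining degrees. Its drops are at least $-\eta$, so it extends to the completions. We have $QA_0\equiv1$ and $A_0Q\equiv1$.

For large $j$, the part of $E_i^\pm$ of degree at most $j$ has dimension $b\,(j-\nu_\pm(H_i))$ plus a constant depending only on $N$. By (7),
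$$\operatorname{ind}A_0=b\sum_\pm\big(\nu_\pm(H_{i+1})-\nu_\pm(H_i)\big)=2b\big(\tau(H_{i+1})-\tau(H_i)\big).$$

*Step 3: the remaining terms.* We have $QA\equiv1+QA_1$, and the drops of $QA_1$ are at least $\delta/2-\eta>0$. So $QA$ is Fredholm of index zero. Hence $A$ is Fredholm and $\operatorname{ind}A=\operatorname{ind}A_0$. Including the finite-dimensional summands $V_i$ and $V_{i+1}$ gives the stated formula.

Finally, $\partial\bar\kappa_i=\bar\kappa_i\partial$ has finite rank, and the image of $\bar\kappa_i$ has finite codimension. So $\partial$ has finite rank on $D_{i+1}$. ∎

### 5.5. Conclusion

By Lemmas 4 and 5 and induction, the composite
$$\bar\kappa=\bar\kappa_{l-1}\cdots\bar\kappa_0:\ D_0\to D_l$$
is Fredholm, with
$$\operatorname{ind}\bar\kappa=2b\,\tau(H)-v(H).$$
It has a left inverse up to chain homotopy. Since $\partial=0$ on $D_0$, this is an actual left inverse. So $\bar\kappa$ is injective, and its index is at most zero.

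This proves (4), and with it Theorems C, A and B. ∎

## References

[AFM] P. Albers, U. Fuchs, W. Merry, *Orderability and the Weinstein conjecture*, Compos. Math. 151 (2015).

[AK1] P. Albers, J. Kang, *Vanishing of Rabinowitz Floer homology on negative line bundles*, Math. Z. 285 (2017); arXiv version updated December 2025.

[AK2] P. Albers, J. Kang, *Rabinowitz Floer homology of negative line bundles and Floer Gysin sequence*, Adv. Math. (2023), arXiv:2207.07179.

[AM] P. Albers, W. Merry, *Orderability, contact non-squeezing, and Rabinowitz Floer homology*, J. Symplectic Geom. 16 (2018).

[Al] S. Allais, *On the minimal number of translated points in contact lens spaces*, Proc. Amer. Math. Soc. 150 (2022).

[BKK] J. Bae, J. Kang, S. Kim, *Rabinowitz Floer homology for prequantization bundles and Floer Gysin sequence*, Math. Ann. (2024), arXiv:2311.17866.

[BX] S. Bai, G. Xu, *Integral Hamiltonian Floer theory: Foundations*, arXiv:2606.15847. The perturbation scheme is developed in arXiv:2201.02688.

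[BZ] M. S. Borman, F. Zapolsky, *Quasimorphisms on contactomorphism groups and contact rigidity*, Geom. Topol. 19 (2015).

[Ca] D. Cant, *Contactomorphisms of the sphere without translated points*, J. Symplectic Geom. (2024).

[CKZ] D. Cant, E. Kilgore, J. Zhang, *Equivariant Floer cohomology for contactomorphisms of quotient spaces*, arXiv:2602.21152.

[Cr] M. Crainic, *On the perturbation lemma, and deformations*, arXiv:math/0403266.

[EKP] Y. Eliashberg, S. S. Kim, L. Polterovich, *Geometry of contact transformations and domains: orderability versus squeezing*, Geom. Topol. 10 (2006).

[EP] Y. Eliashberg, L. Polterovich, *Partially ordered groups and geometry of contact transformations*, Geom. Funct. Anal. 10 (2000).

[Gi] A. Givental, *Nonlinear generalization of the Maslov index*, Adv. Soviet Math. 1 (1990).

[GKPS] G. Granja, Y. Karshon, M. Pabiniak, S. Sandon, *Givental's non-linear Maslov index on lens spaces*, Int. Math. Res. Not. (2021).

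[HS] J. Hedicke, E. Shelukhin, *Non-orderability and the contact Hofer norm*, arXiv:2411.19887.

[MN] M. Meiwes, K. Naef, *Translated points on hypertight contact manifolds*, J. Topol. Anal. 10 (2018).

[Sa] S. Sandon, *A Morse estimate for translated points of contactomorphisms of spheres and projective spaces*, Geom. Dedicata 165 (2013).

[SS] P. Seidel, I. Smith, *Localization for involutions in Floer cohomology*, Geom. Funct. Anal. 20 (2010).

[SZ] D. Salamon, E. Zehnder, *Morse theory for periodic solutions of Hamiltonian systems and the Maslov index*, Comm. Pure Appl. Math. 45 (1992).

[Te] B. Tervil, *Translated points for prequantization spaces over monotone toric manifolds*, J. Symplectic Geom. (2021), arXiv:1811.09984.
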